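\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcomm{}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\mx}{{\boldsymbol x}}
\newcommand{\my}{{\boldsymbol y}}
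\newcommand{\perfd}{{\rm perfd}}
\newcommand{\perf}{{\rm perf}}
\newcommand{\ep}{e_{\rm perfd}}
\newcommand{\sig}{s_{\rm perfd}}
\newcommand{\ehk}{e_{\rm HK}}
\newcommand{\Ahat}{\widehat A_\infty}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\height}{ht}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title[The lower semicontinuity of the perfectoid signature]
{\bf The lower semicontinuity\\ of the perfectoid signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an excellent normal domain of characteristic zero such that $R/pR$ is F-finite. We prove that the perfectoid signature is lower semicontinuous, and the perfectoid Hilbert--Kunz multiplicity upper semicontinuous, on the set of primes of $R$ containing $p$. No Gorenstein hypothesis is needed.
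\end{abstract}
\maketitle

\section{Introduction and terminology}

We fix a prime number $p$, and $q,q'$ always stand for powers of $p$. Rings are commutative, $\ell$ denotes length, and $k(P)$ is the residue field at a prime $P$. For a domain $R$ we write $R^+$ for its absolute integral closure and $[S:R]$ for the generic degree of a module-finite extension. A local domain has \emph{mixed characteristic} if it has characteristic zero and $p$ lies in its maximal ideal.

Semicontinuity is what turns a numerical invariant of local rings into a geometric one. In characteristic $p$ it was established for the Hilbert--Kunz functions by Kunz \cite{K} and Shepherd-Barron \cite{SB}, and for the Frobenius splitting numbers by Enescu and Yao \cite{EY}. The limits of these sequences, the Hilbert--Kunz multiplicity \cite{Mo} and the F-signature \cite{T}, were treated by Smirnov \cite{Sm}, Polstra \cite{P}, and Polstra and Tucker \cite{PT}, and over general excellent rings by Lyu and Meng \cite{LM}.

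Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} extended the two limits to mixed characteristic. Let $(R,\fm,k)$ be a complete local domain of mixed characteristic with $k$ perfect, and let $\mx=p,x_2,\dots,x_d$ be a system of parameters. Then $R$ is finite over $A=W(k)[[x_2,\dots,x_d]]$. Adjoining all $p$-power roots of $\mx$ to $A$ and completing $p$-adically gives a perfectoid ring $\Ahat$, whose $\mx$-power torsion modules have a normalized length $\lambda$. Let $R_\perfd$ be the perfectoidization of $R\otimes_A\Ahat$, and let $u$ generate the socle of the injective hull $E=E_R(k)$. The \emph{perfectoid Hilbert--Kunz multiplicity} of an $\fm$-primary ideal $I$ and the \emph{perfectoid signature} of $R$ are
$$
\ep^{\mx}(I)=\lambda(R_\perfd/IR_\perfd),\qquad
\sig^{\mx}(R)=\lambda\big(R_\perfd\cdot(1\otimes u)\big),
$$
where $1\otimes u\in R_\perfd\otimes_RE$. The second formula is the definition of the Frobenius splitting numbers used in \cite{Y,EY}, with $R_\perfd$ in place of the Frobenius. By \cite{CLMST} these numbers detect regularity, and for $\QQ$-Gorenstein rings the signature is positive exactly when $R$ is BCM-regular. A version for pairs, continuous in the coefficient of the divisor, is developed in \cite{CF}.

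The main result of this paper is that both invariants are semicontinuous. Along the way we show that they behave under localization and flat local maps as they do in characteristic $p$. To our knowledge these properties were open. The classical proofs do not adapt directly, because there is no Frobenius, hence no sequence of coherent modules to approximate with, and because $R_\perfd$ is built from parameters chosen separately at each point. We replace it by the following data, which are algebraic over $R$ and can be spread out.

Let $(R,\fm)$ be an excellent normal local domain of mixed characteristic and dimension $d$. Call an ideal of an $R$-algebra \emph{open} if it contains a power of $\fm$. A finitely generated open ideal $\fb$ of $R^+$ is extended from an open ideal $\fb_0$ of a module-finite normal extension $S\subseteq R^+$. Put
$$
\bar e_R(\fb)=\frac1{[S:R]}\lim_{q\to\infty}\frac{\ell_R\big(S/(pS+\fb_0^{[q]})\big)}{q^{d-1}}.
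$$
This is a classical Hilbert--Kunz multiplicity. By the associativity formula it does not depend on $S$, and it depends only on the image of $\fb$ in $R^+/\sqrt{pR^+}$. For an arbitrary open ideal, $\bar e_R$ is the infimum over its finitely generated open subideals. For an open ideal $J$ of $R^+$ we set
$$
e_R(J)=\int_0^\infty \bar e_R(J:_{R^+}p^a)\,da.
$$
The integrand is defined for rational $a$, is nonincreasing, and vanishes for large $a$. So the integral is an infimum of Riemann sums:
\begin{equation}\label{riemann}
e_R(J)=\inf\ \frac1q\sum_{j\ge0}\bar e_R(\fb_j),
\end{equation}
taken over all $q$ and all finitely generated open ideals $\fb_j$ of $R^+$, almost all equal to $R^+$, such that $p^{j/q}\fb_j\subseteq J$.

\begin{Def}\label{def}
Let $(R,\fm)$ be an excellent normal local domain of mixed characteristic with $R/pR$ F-finite, and let $\widehat R$ be its completion.
\begin{enumerate}
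\item For an open ideal $I$ of $R$, put $\ep(I)=e_{\widehat R}(I\widehat R^+)$. Put $\ep(R)=\ep(\fm)$.
\item Put $\sig(R)=\inf\{\ep(I)-\ep(I')\}$, the infimum being over open ideals $I\subseteq I'$ of $R$ with $\ell(I'/I)=1$.
\end{enumerate}
\end{Def}

Part (2) copies the description of the F-signature in \cite{WY,PT}. The notation is justified by the next result, which is proved in Section~\ref{sec:finite} and is our principal tool.

\begin{Thm}\label{agree}
If $R$ is a complete normal local domain of mixed characteristic with perfect residue field, then $\ep^{\mx}(I)=\ep(I)$ and $\sig^{\mx}(R)=\sig(R)$ for every $\fm$-primary ideal $I$ and every $\mx$ as above.
\end{Thm}

\section{The semicontinuity problem}

Recall that a real function $f$ on a topological space is lower semicontinuous if all sets $\{f>r\}$ are open, and upper semicontinuous if $-f$ is lower semicontinuous. We can now state our goal.

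\begin{Thm}\label{main}
Let $R$ be an excellent normal domain of characteristic zero such that $R/pR$ is F-finite. On $V(p)\subseteq\Spec(R)$, the function $P\mapsto\sig(R_P)$ is lower semicontinuous and the function $P\mapsto\ep(R_P)$ is upper semicontinuous.
\end{Thm}

The hypotheses hold for every normal domain of characteristic zero that is essentially of finite type over $\ZZ$ or over a complete local ring with F-finite residue field. As in \cite{EY}, we shall use Nagata's criterion; see \cite[Proposition~2.6]{EY}.

\begin{Prop}\label{nagata}
A subset $U$ of the spectrum of a Noetherian ring is open if and only if it is stable under generization and, for each $P\in U$, contains a nonempty open subset of $V(P)$.
\end{Prop}

The rest of this section collects standard estimates in characteristic $p$; compare \cite{T,P}. Let $D$ be an F-finite regular domain and $\fp$ a prime of height $d$. Write $\ell_\fp(M)=\ell_{D_\fp}(M_\fp)$. Here and later, when a prime $\fp$ of a base ring has been fixed, an ideal of an algebra is \emph{open} if it contains a power of $\fp$ after localization at $\fp$. For an open ideal $\fc$ of a finite $D$-algebra $\Gamma$, let $\ehk(\fc)=\lim\ell_\fp(\Gamma/\fc^{[q]})/q^d$. If $\Gamma\supseteq D$ is a domain, put
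$$\mu_\fp(\fc)=\ehk(\fc)/[\Gamma:D].$$
This number does not change when $\fc$ is extended to a larger finite domain. It is therefore defined for finitely generated open ideals of any domain integral over $D$, and for all open ideals by taking the infimum.

\begin{Lma}\label{charp}
Let $0\ne c\in D$, and let $\Gamma$ be a reduced, finite, torsion-free $D$-algebra. There is a constant $C$ such that for all $q$ and all primes $\fp$, with $d=\height(\fp)$:
\begin{enumerate}
\item $\ell_\fp\big(D/(cD+\fp^{[q]})\big)\le Cq^{d-1}$;
\item $\ehk(\fc)\le\ell_\fp(\Gamma/\fc)+Cq^{d-1}$ for every ideal $\fc$ of $\Gamma$ with $\fp^{[q]}\subseteq\fc_\fp$.
\end{enumerate}
Moreover, for fixed $\fp$ and a fixed open ideal $\fq$ of $D$:
\begin{enumerate}
\item[(3)] $\mu_\fp(c^{1/q}\fc+\fq)\le\mu_\fp(\fc+\fq)+O(1/q)$, uniformly in the ideal $\fc$ of $D^+$.
\end{enumerate}
\end{Lma}

\begin{proof}
(1) As $D$ is strongly F-regular, some $D$-linear map $D^{1/q_0}\to D$ sends $c^{1/q_0}$ to $1$. So $c\notin\fp^{[q_0]}D_\fp$, and the order of $c$ at any $\fp$ is at most $q_0\dim(D)<\infty$. The length in question is at most $q^{d-1}$ times this order.

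(2) Generically $\Gamma^{1/p}$ is free over $\Gamma$ of rank $b=[D^{1/p}:D]$, and $b=p^d[k(\fp)^{1/p}:k(\fp)]$. Choose a $\Gamma$-linear map $\Gamma^b\to\Gamma^{1/p}$ whose cokernel is $D$-torsion. Tensoring with $\Gamma/\fc$ and applying (1) to an element killing the cokernel gives
$\ell_\fp(\Gamma/\fc^{[p]})\le p^d\ell_\fp(\Gamma/\fc)+C'q^{d-1}$, with $C'$ independent of $\fp$, $\fc$ and $q$. Iterate and sum the geometric series.

(3) Since $\fc+\fq\subseteq(c^{1/q}\fc+\fq):c^{1/q}$, the difference is at most $\mu_\fp((c^{1/q})+\fq)=q^{-d}\ell_\fp(D/(cD+\fq^{[q]}))$. Now use (1).
\end{proof}

\begin{Lma}\label{spreadp}
Assume that $D/\fp$ is regular. Let $\Gamma$ be a module-finite extension domain of $D$, let $\fc\subseteq\Gamma$ contain a power of $\fp$, and let $\eps>0$. There is $f\in D\setminus\fp$ such that
$$\mu_\fr(\fc+(\my))\le\mu_\fp(\fc)+\eps$$
whenever $\fr\supseteq\fp$ is a prime not containing $f$, and $\my$ is a sequence in $D$ that gives a regular system of parameters of $(D/\fp)_\fr$.
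\end{Lma}

\begin{proof}
Let $\fp^{[q_0]}\subseteq\fc$, fix $q$, and put $m=\ell_\fp(\Gamma/\fc^{[q]})$. After some $f\notin\fp$ is inverted, $\Gamma/\fc^{[q]}$ has a filtration by $m$ copies of $D/\fp$; see \cite[Lemma~3.2]{EY}. If $h=\height(\fr/\fp)$, it follows that $(\fc+(\my))^{[q]}$ has colength at most $mq^h$ at $\fr$. Lemma~\ref{charp}~(2), applied to this ideal at $\fr$, gives
$$q^{d+h}\ehk(\fc+(\my))\le mq^h+C(q_0q)^{d+h-1}.$$
Since $d+h\le\dim(D)$ and $m/q^d\to\ehk(\fc)$, it suffices to choose $q$ large.
\end{proof}

\section{Module-finite extensions of regular rings}\label{sec:finite}

By a \emph{chart} we mean a $p$-adically complete Noetherian domain $A$ of characteristic zero, together with $x_1,\dots,x_s\in A$, such that $\bar A=A/pA$ is a regular domain with $p$-basis $x_1,\dots,x_s$. Then $A$ is regular. It is also excellent, because $\bar A$ is F-finite; see \cite{K,KS}. A power series ring over the Cohen ring of an F-finite field is an example. In this section we fix a chart $A$ and a prime $\fp$ containing $p$. We write $e_\fp$ and $\bar e_\fp$ for $e_{A_\fp}$ and $\bar e_{A_\fp}$.

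Choose compatible roots in $A^+$ and put $A_q=A[p^{1/q},x_1^{1/q},\dots,x_s^{1/q}]$. Adjoining these roots formally gives a free $A$-algebra whose quotient by $p^{1/q}$ is $\bar A^{1/q}$. That algebra is therefore a regular domain, and so it is $A_q$. Let $A_\infty=\bigcup A_q$. Its $p$-adic completion $\Ahat$ is perfectoid. With $\Lambda_0=\bar A[t]$, the tilt $\Lambda$ of $\Ahat$ is the $t$-adic completion of $\Lambda_0^\perf$, and $A_\infty/p=\Lambda/t$. We also write $\fp$ for the corresponding primes of $\bar A$ and of $\Lambda_0$, the latter containing $t$.

Let $M$ be an $A_\infty$-module such that $M_\fp$ is killed by a power of $\fp$. Its \emph{normalized length} $\lambda(M)=\lambda_\fp(M)$ depends only on $M_\fp$ and is defined as follows. If $M=M_q\otimes_{A_q}A_\infty$ with $M_q$ finitely generated, then $\lambda(M)=\ell_\fp(M_q)/[A_q:A]$. For a finitely generated module one takes the infimum over the finitely presented modules mapping onto it, and in general the supremum over finitely generated submodules. The function $\lambda$ is additive on short exact sequences and is continuous along increasing unions of submodules \cite{Fa,GR}; see also \cite{CLMST}.

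We need two results of Bhatt and Scholze. Every integral $A_\infty$-algebra $\cS$ has a universal map to a perfectoid $\Ahat$-algebra $\cS_\perfd$ \cite[Theorem~10.11]{BS}, and $\cS\mapsto\cS_\perfd$ is a sheaf for the arc topology \cite[Proposition~8.10 and Corollary~8.11]{BS}. By the universal property, perfectoidization commutes with finite products, completed filtered colimits and completed perfectoid base change. A perfectoid $\Ahat$-algebra $B$ with tilt $T$ satisfies $B=W(T)/(p-[t])$ and $B/p=T/t$. For $h\in\Lambda$ and $0<\eps\in\ZZ[1/p]$, we let $h^\eps$ act on $\Ahat$-modules through its Teichm\"uller representative.

\begin{Lma}\label{small}
Let $0\ne h\in\Lambda$. A module killed by all $h^\eps$ has normalized length zero. If $\lambda(M)<\infty$, then $\lambda(0:_Mh^\eps)=\lambda(M/h^\eps M)$ tends to $0$ with $\eps$.
\end{Lma}

\begin{proof}
Write $h=t^a(h_0+t^bh_1)$ with $b>0$ and $0\ne h_0\in\bar A^\perf$. Filtering by powers of $t^{b/q}$ gives
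$$\lambda\big(\Lambda/(\fp,h^{1/q})\big)\le \frac aq+\Big\lceil\frac qb\Big\rceil\,\frac bq\,\mu_\fp\big(\fp+(h_0^{1/q})\big),$$
where $\mu_\fp$ is taken over $\bar A$. This is $O(1/q)$ by Lemma~\ref{charp}~(3), and the first assertion follows. The second follows from it by additivity and continuity.
\end{proof}

Let $\fP$ be a prime of $A^+$ over $pA$, and let $\pi\colon A^+\to A^+/\fP=\bar A^+$. The completion of $A^+_\fP$ is a perfectoid valuation ring. Its tilt $V\supseteq\Lambda$ is a complete valuation ring with algebraically closed fraction field $\Omega$, and its valuation $v$, normalized by $v(t)=1$, has value group $\QQ$ \cite{Sch}.

Let $\cG=\operatorname{Aut}(A^+/A_\infty)$. Only one prime of $A_\infty$ lies over $pA$, so $\cG$ acts transitively on the primes of $A^+$ over $pA$. In a finite Galois extension of $A$ these primes all have the same ramification index and residue degree. The associativity formula thus gives
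\begin{equation}\label{haar}
\bar e_\fp(\fb)=\int_\cG\mu_\fp(\pi\tau(\fb))\,d\tau
\end{equation}
for every finitely generated open ideal $\fb$ of $A^+$, where $d\tau$ is the Haar probability measure and $\mu_\fp$ is taken over $\bar A$.

The next lemma is the discriminant argument of \cite[Lemma~6.5]{HH}, carried out in the tilt.

\begin{Lma}\label{galois}
Let a group $G$ of order $n$ act on a ring $\cS$ with $\cS^G=A_\infty$. Assume that there is an $A_\infty$-algebra map $\iota\colon\cS\to A^+$ such that the maps $\iota\sigma$, $\sigma\in G$, are distinct. Let $B=\cS_\perfd$, with tilt $T$.
\begin{enumerate}
\item For every subgroup $H$ we have $B^H=(\cS^H)_\perfd$, and this ring has tilt $T^H$.
\item There is $y\in T$ whose $n$ images in $V$, under the maps induced by the $\iota\sigma$, are distinct. If $\Delta$ is the discriminant of $\prod_\sigma(Y-\sigma y)\in\Lambda[Y]$, then $\Delta\ne0$, and for all $q$
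$$\Delta^{1/q}T\subseteq\Lambda[y^{1/q}]=\bigoplus_{0\le j<n}\Lambda y^{j/q}.$$
\end{enumerate}
\end{Lma}

\begin{proof}
The maps $\cS^H\to\cS$ and $\cS\otimes_{\cS^H}\cS\to\prod_H\cS$ are integral and surjective on spectra, so they are arc covers. This gives the first part of (1). The second holds because $T=\varprojlim_{b\mapsto b^p}B$.

The $n$ induced $\Lambda$-algebra maps $T\to V$ are distinct, since $B$ is recovered from $T$. As $\Lambda$ is an infinite domain, one element $y$ separates them all. Then $\Delta\neq0$, and $1,\dots,y^{n-1}$ are independent by Vandermonde. For $z\in T$ the polynomial $\sum_\sigma\sigma(z)\prod_{\tau\ne\sigma}(Y-\tau y)$ has coefficients in $T^G=\Lambda$, and its value at $y$ is $z\prod_{\tau\ne1}(y-\tau y)$. Hence $\Delta T\subseteq\Lambda[y]$. Now take $q$th roots.
\end{proof}

Call a perfectoid $\Ahat$-algebra \emph{bounded} if there is a linear map from a finite free $\Lambda$-module to its tilt whose kernel and cokernel are killed by a nonzero element of $\Lambda$. In Lemma~\ref{galois}, $B$ is bounded and $T\otimes\Frac(\Lambda)$ is a $G$-Galois algebra. Consequently $B^H$ is bounded too, and $T$ is generically free of rank $|H|$ over $T^H$.

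\begin{Lma}\label{rank}
Let $B'\to B$ be a map of bounded algebras, with tilts $T'\to T$, such that $T\otimes\Frac(\Lambda)$ is free of rank $r$ over $T'\otimes\Frac(\Lambda)$.
\begin{enumerate}
\item There is $0\ne h\in\Lambda$ such that, for all $m$ and $\eps$, there are $B'$-linear maps $(B'/p^m)^r\rightleftarrows B/p^m$ with both composites equal to $h^\eps$.
\item If $M$ is a finitely generated $B'$-module and $M_\fp$ is killed by a power of $\fp$, then $\lambda(M)<\infty$ and $\lambda(M\otimes_{B'}B)=r\lambda(M)$.
\end{enumerate}
\end{Lma}

\begin{proof}
(1) Let $b_1,\dots,b_r\in T$ be a generic basis. By boundedness, the kernel and cokernel of the resulting map $(T')^r\to T$ are killed by some $h\neq0$. Those of the map given by the $b_i^{1/q}$ are then killed by $h^{1/q}$. Filtering by powers of $p$, we see that the kernel and cokernel of the map $W_m(T')^r\to W_m(T)$ given by the $[b_i^{1/q}]$ are killed by $[h^{m/q}]$. So there is a map in the other direction with both composites $[h^{2m/q}]$. Take $2m/q\le\eps$ and reduce modulo $p-[t]$.

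(2) By (1) for $\Ahat\to B'$, each $h^\eps M$ lies in an $\Ahat$-submodule with a bounded number of generators. Hence $\bigcup_\eps h^\eps M$ has finite normalized length, and so does $M$ by Lemma~\ref{small}. For the equality, tensor the maps of (1) with $M$ and use Lemma~\ref{small} again.
\end{proof}

A \emph{level} of degree $n$ is a ring $B=\cS_\perfd$, where $\cS\subseteq A^+$ is the integral closure of $A_\infty$ in a Galois extension of degree $n$. Lemma~\ref{galois} applies to levels. The $p$-adic completion of $A^+$ is perfectoid, so
$$A^+/p^m=\varinjlim B/p^m,$$
the colimit being over all levels. Let $J$ be a finitely generated open ideal of $A^+$. Adding a large power $\fp^m$ to $J$ changes none of our invariants, and we shall do so without comment. Then $J$ comes from a finitely generated ideal $J_B\supseteq\fp^mB$ of some level. Any two choices agree at a higher level, so by Lemma~\ref{rank} the number $\lambda(B/J_B)/n$ depends only on $J$.

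We compute it by counting initial forms, as is done in the theory of Newton--Okounkov bodies \cite{LaM}. Fix a level $B$ with group $G$ and tilt $T$, and consider the map $T\to V^G=\prod_{\sigma\in G}V$ of Lemma~\ref{galois}. Filter $V^G$ by the minimum $v$ of the valuations of the coordinates. Let $\ini(z)\in(\gr V)^G$ denote the initial form of $z$, with $\ini(0)=0$. The integral closure of $\Lambda_0$ in $\gr V$ is
$$\Theta=\bar A^+[t^a:a\in\QQ_{\ge0}].$$
The coordinates of $z\in T$ are the roots of $\prod(Y-\sigma z)\in\Lambda[Y]$, so $\ini(z)\in\Theta^G$. For an ideal $\fa$ of $T$, let $\ini(\fa)$ be the ideal of $\Theta^G$ generated by the initial forms of its elements. For an open ideal $\fc=\prod\fc_\sigma$ of $\Theta^G$, put $\nu(\fc)=\sum_\sigma\mu_\fp(\fc_\sigma)$, with $\mu_\fp$ taken over $\Lambda_0$.

\begin{Prop}\label{initial}
If $\fa\subseteq T$ contains $t$ and a power of $\fp$, then $\lambda(T/\fa)=\nu(\ini(\fa))$.
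\end{Prop}

\begin{proof}
Fix an ideal $\fq=(t)+\fp^m$ of $\Lambda_0$ with $\fq\subseteq\fa$. It is homogeneous with respect to $t$.

\emph{Step 1: a Noetherian model.} Let $y$ be as in Lemma~\ref{galois}. Approximate its polynomial $t$-adically by a monic polynomial over $\Lambda_0^\perf$. By continuity of roots, the new roots form an element $y_0\in V^G$ close to $y$. We make the approximation so close that the $\Omega$-linear automorphism $\theta$ of $\Omega^G$ with $\theta(y^j)=y_0^j$ for $j<n$ is given by a matrix congruent to the identity modulo the maximal ideal of $V$. After applying a power of the Frobenius to $y$ and $y_0$, we may assume that the polynomial of $y_0$ has coefficients in $\Lambda_0$. Let $\Delta_0$ be its discriminant. Then $\Delta_0=\det(\theta)^2\Delta$, so
$$\delta:=\ini(\Delta_0)=\ini(\Delta)\in\Lambda_0\setminus\{0\}.$$
Let $\theta_q$ be the entrywise $q$th root of $\theta$. It sends $y^{j/q}$ to $y_0^{j/q}$ for $j<n$, and it preserves initial forms.

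Put $N=\Lambda_0[y_0]\subseteq V^G$ and $\Gamma=\gr N\subseteq\Theta^G$. The ring $\Gamma$ is reduced, and is torsion-free and integral over $\Lambda_0$. Let $w_1,w_2,\dots$ be the extensions of the $t$-adic valuation to the \'etale algebra $N\otimes\Frac(\Lambda_0)$, with ramification indices $e_i$ and residue degrees $f_i$. By the approximation theorem, inverting the nonzero homogeneous elements of $\Lambda_0$ turns $\Gamma$ into the product of the graded rings of the $w_i$, which are domains of rank $e_if_i$. As the valuation is discrete, exactly $e_if_i$ coordinates $\sigma$ induce $w_i$. Since $\Lambda_0$ is excellent, $\Gamma$ is finite over $\Lambda_0$. The associativity formula now gives $\ehk(\fc)=\nu(\fc\Theta^G)$ for open ideals $\fc$ of $\Gamma$.

Write $\ell'(M)=\ell_\fp(M)/[\Lambda_0^{1/q'}:\Lambda_0]$. Transporting by the Frobenius, we obtain
\begin{equation}\label{lim}
\lim_{q'\to\infty}\ell'(\Gamma^{1/q'}/\fc\Gamma^{1/q'})=\nu(\fc\Theta^G)
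\end{equation}
for a fixed open ideal $\fc$ of some $\Gamma^{1/q_0}$. Likewise Lemma~\ref{charp}~(2) gives
\begin{equation}\label{unif}
\ell'(\Gamma^{1/q'}/\fc)\ge\nu(\fc\Theta^G)-O(1/q')
\end{equation}
uniformly for all ideals $\fc\supseteq\fq$ of $\Gamma^{1/q'}$. Note also that $\gr(N^{1/q'})=\Gamma^{1/q'}$, and that elements of $N^{1/q'}$ of large valuation lie in $tN^{1/q'}$. So a $\Lambda_0^{1/q'}$-submodule $Z\supseteq\fq N^{1/q'}$ of $N^{1/q'}$ has the same colength as $\gr Z\subseteq\Gamma^{1/q'}$.

\emph{Step 2: lattices.} Fix $q$ and put $F=\Lambda[y^{1/q}]$. Since $\Delta^{1/q}T\subseteq F$, Lemma~\ref{small} shows that
\begin{equation}\label{F}
\lambda\big(F/(\fa\cap F)\big)\longrightarrow\lambda(T/\fa)\quad\text{as }q\to\infty.
\end{equation}
For $q'\ge q$, put
$$L=\Lambda_0^{1/q'}[y_0^{1/q}],\qquad U=L\cap\theta_q(\fa\cap F).$$
The usual property of the discriminant gives $\Delta_0^{1/q}N^{1/q'}\subseteq L\subseteq N^{1/q'}$. The map $\theta_q$ identifies $F$ with $L\otimes_{\Lambda_0^{1/q'}}\Lambda$. As $\fa\cap F$ contains $tF$, it is the increasing union over $q'$ of the modules $U\otimes\Lambda$. Therefore
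\begin{equation}\label{L}
\lambda\big(F/(\fa\cap F)\big)=\lim_{q'\to\infty}\ell'(L/U).
\end{equation}

\emph{Step 3: the lower bound.} Let $Z=\{z\in N^{1/q'}:\Delta_0^{1/q}z\in U\}$. Then $N^{1/q'}/Z$ embeds in $L/U$, and $\gr Z$ lies in the ideal $\fc=\Gamma^{1/q'}\cap(\ini(\fa):\delta^{1/q})$. By \eqref{unif} and Lemma~\ref{charp}~(3),
$$\ell'(L/U)\ge\nu(\fc\Theta^G)-O(1/q')\ge\nu(\ini(\fa))-O(1/q)-O(1/q').$$
With \eqref{L} and \eqref{F}, this proves $\lambda(T/\fa)\ge\nu(\ini(\fa))$.

\emph{Step 4: the upper bound.} Let $z_1,\dots,z_k\in\fa$ have nonzero initial forms $\gamma_1,\dots,\gamma_k$. Multiplication by $\Delta^{1/q}z_i$ maps $F$ into $\fa\cap F$. Approximate its matrix, modulo a high power of $t$, by a matrix over $\Lambda_0^\perf$. For all large $q'$ this matrix defines a map $\phi_i\colon L\to U$. If the power of $t$ exceeds $v(z_i)+2v(\Delta)$, the approximation does not affect leading terms. That is, for $0\neq z\in N^{1/q'}$, the element $\phi_i(\Delta_0^{1/q}z)$ has valuation at least $v(z)+v(z_i)+2v(\Delta)/q$, and its class in that degree is $\delta^{2/q}\gamma_i\ini(z)$. Thus $Z'=U+\fq N^{1/q'}$ satisfies
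$$\gr Z'\supseteq(\delta^{2/q}\gamma_1,\dots,\delta^{2/q}\gamma_k,\fq)\,\Gamma^{1/q'}.$$
The kernel of $L/U\to N^{1/q'}/Z'$ is killed by $\Delta_0^{1/q}$, so its length is at most that of $L/(\fq,\Delta_0^{1/q})L$. From \eqref{lim} and \eqref{L} we get
$$\lambda\big(F/(\fa\cap F)\big)\le\nu(\delta^{2/q}\gamma_1,\dots,\delta^{2/q}\gamma_k,\fq)+n\lambda\big(\Lambda/(\fq,\Delta_0^{1/q})\big).$$
Let $q\to\infty$. By \eqref{F} and Lemmas~\ref{charp}~(3) and~\ref{small}, $\lambda(T/\fa)\le\nu(\gamma_1,\dots,\gamma_k,\fq)$. Taking the infimum over the $z_i$ finishes the proof.
\end{proof}

\begin{Thm}\label{formula}
Let $J$ be a finitely generated open ideal of $A^+$ that comes from an ideal $J_B$ of a level $B$ of degree $n$. Then $\lambda(B/J_B)=n\,e_\fp(J)$.
\end{Thm}

\begin{proof}
The $p$-adic filtration of $B/J_B$ is finite, with factors
$$B/\big((J_B:p^i)+pB\big)=T/\fa_i,$$
where $t\in\fa_i$. Write the $\sigma$-component of $\ini(\fa_i)$ as $\bigoplus_a\fc_{i,\sigma,a}t^a$, with ideals $\fc_{i,\sigma,a}$ of $\bar A^+$. The colength of a homogeneous ideal is the sum of its colengths in each degree. Applying this to Frobenius powers of finitely generated subideals, we can rewrite Proposition~\ref{initial} as
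\begin{equation}\label{sum}
\frac1n\lambda(B/J_B)=\sum_{i\ge0}\int_0^1\frac1n\sum_{\sigma\in G}\mu_\fp(\fc_{i,\sigma,a})\,da,
\end{equation}
where $\mu_\fp$ is now taken over $\bar A$.

Let $z\in\fa_i$ with $b=v(z)\le a<1$. Its image in $A^+/p$ lifts to an element of $J:p^i$ having valuation at least $b$ at every prime over $pA$. By normality this lift is $p^bz'$ for some $z'\in J:p^{i+a}$. If $\tau\in\cG$ lifts $\sigma$, the $\sigma$-component of $\ini(z)$ is $\pi\tau(z')t^b$ up to a unit. Applying \eqref{haar} to the ideal generated by finitely many such $z'$ and a power of $\fp$, we find that the integrand in \eqref{sum} is at least $\bar e_\fp(J:p^{i+a})$. Hence $\lambda(B/J_B)\ge n\,e_\fp(J)$.

Conversely, let $q$ and $\fb_j$ be as in \eqref{riemann}; we may take the $\fb_j$ in $A^+$. Pass to a level that contains generators $z'$ of all the $\fb_j$, and in which $p^{j/q}z'\in J_B$. Write $j/q=i+a$ with $i\in\ZZ$ and $0\le a<1$. The elements $p^az'$ of $J_B:p^i$ show that $\pi\tau(\fb_j)\subseteq\fc_{i,\sigma,a}$ for all $\tau$ lifting $\sigma$. By \eqref{haar}, the right side of \eqref{sum} is at most $\frac1q\sum_j\bar e_\fp(\fb_j)$.
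\end{proof}

\begin{Cor}\label{finite}
Let $R\subseteq A^+$ be a normal module-finite extension of $A$, let $P$ be a prime of $R$ over $\fp$, and let $I$ be an ideal containing a power of $P$. Put $R_\perfd=(R\otimes_AA_\infty)_\perfd$. Then $\ep(IR_P)=e_{R_P}(IR_P^+)$, and
$$\lambda_\fp(R_\perfd/IR_\perfd)=[R:A]\,e_\fp(IA^+)=[k(P):k(\fp)]\,\ep(IR_P).$$
\end{Cor}

\begin{proof}
Let $S$ be the normalization of $A$ in a Galois closure of $\Frac(R)$, with group $G_0$, and write $R=S^H$. Lemma~\ref{galois} applies to $S\otimes_AA_\infty$, and $R_\perfd=(S_\perfd)^H$. Let $B$ be a level of degree $n$ containing $S$. The embeddings $\sigma\in G_0$ induce a $G_0$-equivariant map $S_\perfd\to\prod_{G_0}B$. By equivariance its tilt has constant generic rank, necessarily $n$. Lemma~\ref{rank} and Theorem~\ref{formula} give
$$n\,|H|\,\lambda(R_\perfd/IR_\perfd)=\sum_{\sigma\in G_0}\lambda(B/\sigma(I)B)=n\sum_{\sigma\in G_0}e_\fp(\sigma(I)A^+).$$
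By its definition, $e_\fp$ is invariant under $\operatorname{Aut}(A^+/A)$. This proves the first displayed equality. Directly from the definitions we also have $[R:A]\,e_\fp(IA^+)=[k(P):k(\fp)]\,e_{R_P}(IR_P^+)$.

The completion $A'$ of $A_\fp$ is a chart with the same $x_i$, and $\widehat{R_P}$ is a factor of $R\otimes_AA'$. Since perfectoidization commutes with base change and products, the module $(R_\perfd/IR_\perfd)_\fp$ and its normalized length are unchanged when $A\subseteq R$ is replaced by $A'\subseteq\widehat{R_P}$. Applying what we have proved to both extensions yields $e_{R_P}(IR_P^+)=\ep(IR_P)$.
\end{proof}

\begin{Rem}\label{socle}
Let $R$ be an excellent normal local domain, and let $u$ generate the socle of its injective hull $E$. Let $B$ be an $R$-algebra whose modules carry a normalized length, with $\lambda(B/\fm B)<\infty$. Then
$$\lambda\big(B(1\otimes u)\big)=\inf\{\lambda(I'B/IB):I\subseteq I'\text{ open},\ \ell(I'/I)=1\}.$$
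Indeed, any such $I'/I$ maps onto $Ru$ under some map $R/I\to E$. On the other hand $E$ is an increasing union of cyclic modules \cite{Ho}, and the annihilator of $1\otimes u$ is the union of the corresponding annihilators.
\end{Rem}

\begin{proof}[Proof of Theorem~\ref{agree}]
Apply Corollary~\ref{finite} to the chart $W(k)[[x_2,\dots,x_d]]$, and then apply Remark~\ref{socle} to $R_\perfd$.
\end{proof}

Formula \eqref{riemann} provides upper bounds only. The following duality converts them into lower bounds.

\begin{Lma}\label{dual}
Let $B$ be a level, and let $\fq\subseteq A$ be generated by a system of parameters of $A_\fp$. If $M$ is a finitely presented $B/\fq B$-module and $\xi\in M$, then
$$\lambda(B\xi)=\lambda\big(\{\phi(\xi):\phi\in\Hom_B(M,B/\fq B)\}\big).$$
In particular, $\lambda(B/J)+\lambda(B/(\fq B:J))=\lambda(B/\fq B)$ for every finitely generated ideal $J\supseteq\fq B$.
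\end{Lma}

\begin{proof}
We localize at $\fp$. For a matrix $\alpha$ over $B/\fq B$, let $\rk(\alpha)$ be the normalized length of its image. We claim that $\rk(\alpha)=\rk(\alpha^{\rm tr})$.

Let $b_j\in B$ be the image of $[y^{j/q}]$ for $0\le j<n$, and let $\Tr=\sum_\sigma\sigma\colon B\to B^G=\Ahat$. Consider the maps
$$(A_\infty/\fq)^n\xrightarrow{\ f\ }B/\fq B\xrightarrow{\ g\ }(A_\infty/\fq)^n,\qquad f(a)=\sum a_jb_j,\quad g(b)=(\Tr(bb_j))_j.$$
Modulo $p$, the cokernel of $f$ is killed by $\Delta^{1/q}$, and $gf$ has determinant $\Delta^{1/q}$. So the normalized lengths of the cokernels of $f$ and $g$ tend to $0$ as $q\to\infty$. The same is true of the kernels, because the three modules have equal normalized length by Lemma~\ref{rank}. Hence $\rk(\alpha)$ is the limit of the normalized lengths of the images of $g\alpha f$, where $f$ and $g$ act on each coordinate. The transpose of the matrix $g\alpha f$ is $g\alpha^{\rm tr}f$. Both are defined over some Artinian Gorenstein ring $(A_{q'}/\fq)_\fp$, so their images have the same length. The claim follows.

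Now let $\alpha$ present $M$, and lift $\xi$ to a column. The left side of the desired formula is $\rk(\alpha\,|\,\xi)-\rk(\alpha)$, and the right side is $\rk((\alpha\,|\,\xi)^{\rm tr})-\rk(\alpha^{\rm tr})$. For the last assertion, take $M$ free and let the entries of $\xi$ generate $J$.
\end{proof}

\section{Complete local rings}

All local rings $R$, $R'$ in this section are as in Definition~\ref{def}. If $R$ is complete and $p,z_2,\dots,z_d$ is a system of parameters, then $R$ is finite over the chart $A=C[[z_2,\dots,z_d]]$, where $C$ is a coefficient ring. By Corollary~\ref{finite}, $\ep(I)=\lambda(R_\perfd/IR_\perfd)$. Using a composition series, we get for all open ideals $I\subseteq I'$
\begin{equation}\label{squeeze}
\ell(I'/I)\,\sig(R)\le\ep(I)-\ep(I')\le\ell(I'/I)\,\ep(R).
\end{equation}

\begin{Prop}\label{flat}
Let $(R,\fm)\to R'$ be a flat local map with $m=\ell(R'/\fm R')<\infty$. Then $\ep(IR')=m\,\ep(I)$ for every open ideal $I$ of $R$. Consequently $\ep(R)\le\ep(R')$ and $\sig(R)\ge\sig(R')$.
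\end{Prop}

\begin{proof}
We may assume that both rings are complete. Let $J$ be an open ideal of $R^+$ and let $\eps>0$. We first show that there is an extension $\tau\colon R^+\to(R')^+$ of the given map with
\begin{equation}\label{push}
e_{R'}\big(\tau(J)(R')^+\big)\le m\,e_R(J)+\eps.
\end{equation}
Choose ideals $\fb_j$ as in \eqref{riemann}, all defined over one finite normal extension $S$. The ring $S\otimes_RR'$ is torsion-free and generically \'etale over $R'$. Let $\prod S_i$ be its normalization. These two rings are $p$-torsion-free and generically equal, so their reductions modulo $p$ define the same cycle of dimension $d-1$. Flat base change and the associativity formula give
$$\sum_i\frac{[S_i:R']}{[S:R]}\,\bar e_{R'}(\fb_jS_i)=m\,\bar e_R(\fb_j).$$
The weights add up to $1$. So for some $i$ we have $\sum_j\bar e_{R'}(\fb_jS_i)\le m\sum_j\bar e_R(\fb_j)$. Taking $\tau$ to extend $S\to S_i$ proves \eqref{push}. In particular $\ep(IR')\le m\,\ep(I)$.

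Take charts for $R$ and $R'$ with the same $z_i$, and let $\fq=(p^k,z_2^k,\dots,z_d^k)\subseteq I$. By Lemma~\ref{rank}, $\ep(\fq R)$ and $\ep(\fq R')$ are Hilbert--Samuel multiplicities, so $\ep(\fq R')=m\,\ep(\fq R)$. By Lemma~\ref{dual} and Theorem~\ref{formula}, there is a finitely generated open ideal $J$ of $R^+$ with $IJ\subseteq\fq R^+$ and $e_R(J)\le\ep(\fq R)-\ep(I)+\eps$. The same two results for $R'$, together with \eqref{push}, give
$$\ep(IR')\ge\ep(\fq R')-e_{R'}\big(\tau(J)(R')^+\big)\ge m\,\ep(I)-(m+1)\eps.$$
This proves the equality. If $\ell(I'/I)=1$, then $\ell(I'R'/IR')=m$, and the two inequalities follow from \eqref{squeeze} for $R'$.
\end{proof}

\begin{Lma}\label{assoc}
Let $(R,\fm)$ be complete, and let $P$ be a prime containing $p$ with $\dim(R/P)=1$. There is $y\in\fm\setminus P$ such that, for every ideal $I$ containing a power of $P$,
$$\lim_{k\to\infty}\frac1k\,\ep(I+y^kR)=\ell\big(R/(P+yR)\big)\,\ep(IR_P).$$
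\end{Lma}

\begin{proof}
Let $A\subseteq R$ be a chart as above, let $\fp=P\cap A$, and let $y\notin\fp$ be a nonunit of $A$. Write $\lambda$ for normalized length at the maximal ideal, and put $g=\ell(A/(\fp+yA))$. Since $\ell(R/(P+yR))=g\,[k(P):k(\fp)]$, Corollary~\ref{finite} reduces us to proving
\begin{equation}\label{asymp}
\lim_{k\to\infty}\frac1k\lambda(M/y^kM)=g\,\lambda_\fp(M)
\end{equation}
for $M=R_\perfd/IR_\perfd$.

Consider first a finitely presented $A_\infty$-module $M$ killed by a power of $\fp$. It descends to a finite module over some $A_q$. The associativity formula for the multiplicity of $y$ on that module gives \eqref{asymp}, and also $\lambda(M/y^kM)\ge kg\lambda_\fp(M)$ for all $k$. A finitely generated $M$ is a filtered colimit of such modules along surjections. Passing to the infimum preserves both this inequality and the upper bound on the limit superior, so \eqref{asymp} holds for it.

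Finally let $M=R_\perfd/IR_\perfd$. By Lemma~\ref{rank}~(1) there are submodules $M_\eps\supseteq h^\eps M$, each generated by $[R:A]$ elements. The kernel and cokernel of $M_\eps/y^kM_\eps\to M/y^kM$ are killed by $h^\eps$. Hence
$$\frac1k\big|\lambda(M/y^kM)-\lambda(M_\eps/y^kM_\eps)\big|\le\lambda\big(M/(y,h^\eps)M\big)+\lambda\big(M_\eps/(y,h^\eps)M_\eps\big).$$
The right side is independent of $k$. By Lemma~\ref{small} it tends to $0$ with $\eps$, and $\lambda_\fp(M_\eps)$ tends to $\lambda_\fp(M)$.
\end{proof}

The next theorem is due in characteristic $p$ to Kunz \cite{K} and Yao \cite{Y}.

\begin{Thm}\label{local}
For every prime $P$ of $R$ containing $p$,
$$\ep(R_P)\le\ep(R)\qquad\text{and}\qquad\sig(R_P)\ge\sig(R).$$
For every flat local map $R\to R'$, we have $\ep(R)\le\ep(R')$ and $\sig(R)\ge\sig(R')$.
\end{Thm}

\begin{proof}
Arguing along a chain of primes, we may assume $\dim(R/P)=1$. If $\widehat P$ is a minimal prime of $P\widehat R$, Proposition~\ref{flat} applies to $R_P\to\widehat R_{\widehat P}$. So we may also assume that $R$ is complete. Let $I\subseteq I'$ contain a power of $P$ and satisfy $\ell(I'R_P/IR_P)=1$. With $y$ as in Lemma~\ref{assoc}, the length of $(I'+y^kR)/(I+y^kR)$ is asymptotic to $k\,\ell(R/(P+yR))$. Apply \eqref{squeeze} to these two ideals, divide by their relative length, and let $k\to\infty$. We obtain
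$$\sig(R)\le\ep(IR_P)-\ep(I'R_P)\le\ep(R).$$
The infimum over $I$ and $I'$ gives the claim for $\sig$, and the choice $I=P$, $I'=R$ gives the claim for $\ep$. For the last statement, localize $R'$ at a minimal prime of $\fm R'$ and use Proposition~\ref{flat}.
\end{proof}

\section{Canonical modules}

The signature is defined as an infimum over infinitely many ideals, and this is of no help in bounding it from below on an open set. In this section we rewrite it as a supremum. We need the following variant of Heitmann's Brian\c con--Skoda theorem \cite{He}. We keep the notation of Section~\ref{sec:finite}.

\begin{Lma}\label{skoda}
Let $b,f,z_1,\dots,z_d\in A^+$ with $z_1=p$, and assume that $b^q\in(f,z_1^N,\dots,z_d^N)A^+$. Then $p^{2/q}b$ lies in the ideal generated by $p$ and the monomials
$$f^{\alpha_0}z_1^{N\alpha_1}\cdots z_d^{N\alpha_d},\qquad 0\le\alpha_i\in\ZZ[1/p],\quad\sum\alpha_i=1/q.$$
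\end{Lma}

\begin{proof}
Let $T$ be the tilt of the $p$-adic completion of $A^+$. Then $T/t=A^+/p$, and $t$ is a nonzerodivisor. Choosing compatible roots gives elements $b^\flat,f^\flat,z_i^\flat$ of $T$, with $z_1^\flat=t$. Put $\fd=(f^\flat,(z_1^\flat)^N,\dots,(z_d^\flat)^N)$ and $g=t\,(b^\flat)^q$.

We claim that $g$ is integral over $\fd$. By the valuative criterion \cite[Proposition~1.1.5 and Theorem~6.8.3]{SH}, it is enough to show that $g\in\fd V'$ for each valuation ring $V'$ between $T/\fr$ and its fraction field, where $\fr$ is a minimal prime. Here $t\neq0$ in $V'$, and we may assume that $t$ is not a unit. Localize $V'$ at $\sqrt{tV'}$ and complete $t$-adically. The result is a perfect valuation ring of rank one. Its untilt is a valuation ring over $A^+$, in which $b,f,z_i$ have the same values as $b^\flat,f^\flat,z_i^\flat$. By the hypothesis, the value of $g$ is strictly larger than that of some generator of $\fd$. That generator then divides $g$ in $V'$, and the claim is proved.

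Since $t^N\in\fd$, there is $k$ such that $t^kg^{q'}\in\fd^{q'}$ for all $q'$. For $q'\ge k$ we get $(tg)^{q'}\in\fd^{q'}$. Take $qq'$th roots and reduce modulo $t$.
\end{proof}

Let $R\subseteq A^+$ be a normal module-finite extension of $A$. Assume that only one prime $P$ of $R$ lies over $\fp$, and that $k(P)=k(\fp)$. Put $\omega=\Hom_A(R,A)$ and $d=\height(\fp)$. As $R$ is normal, $E=H^d_P(\omega_P)$ is the injective hull of $k(P)$. Let $z_1=p,z_2,\dots,z_d\in A$ be a system of parameters of $A_\fp$, and put $\fq=(z_1,\dots,z_d)$. For $0\ne w\in\omega$ consider the \v Cech class
$$u=\Big[\frac{w}{z_1\cdots z_d}\Big]\in E.$$
Identify $\omega$ with a fractional ideal of $R$ so that $w=1$, and put $A^+:\omega=\{f\in A^+:f\omega\subseteq A^+\}$.

\begin{Thm}\label{sup}
Assume that $Pu=0$. Then
$$\sig(R_P)\ge[R:A]\,\sup_\fb\big(e_\fp(\fq A^+)-e_\fp(\fq A^++\fb)\big),$$
where $\fb$ runs over the finitely generated ideals contained in $A^+:\omega$. Equality holds if $u\ne0$.
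\end{Thm}

\begin{proof}
Let $B$ be a level of degree $n$ containing $R$, and put $\rho=\lambda(B(1\otimes u))/n$. If $u\ne0$, then $\sig(R_P)=[R:A]\rho$ by Theorem~\ref{formula}, Corollary~\ref{finite} and Remark~\ref{socle}. If $u=0$, then $\rho=0$. In both cases $\rho$ is independent of the level, and it suffices to show that the supremum is $\rho$.

Put $z=z_1\cdots z_d$ and $\fq_m=(z_1^m,\dots,z_d^m)$, and let $K_m\supseteq\fq B$ be the ideal of $B$ such that $K_m/\fq B$ is the image of $\{\phi(1):\phi\in\Hom_R(\omega,B/\fq_mB)\}$. We have $E=\varinjlim(\omega/\fq_m\omega)_\fp$, and $u$ is represented by $z^{m-1}$ in the $m$th term. The kernel of $z^{m-1}\colon B/\fq B\to B/\fq_mB$ has normalized length zero, by Lemma~\ref{rank} and the corresponding fact over $A_\fp$. So Lemma~\ref{dual}, applied to $1\otimes z^{m-1}\in B\otimes_R\omega/\fq_m\omega$, gives
\begin{equation}\label{Km}
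n\rho=\inf_m\lambda(K_m/\fq B).
\end{equation}
Given $\fb$, pass to a level containing its generators. They lie in every $K_m$, and hence $\rho\ge e_\fp(\fq A^+)-e_\fp(\fq A^++\fb)$.

For the converse, we fix $B$ and compare $K_m$ with $A^+:\omega$. The extension defining $B$ descends to a Galois extension of some $\Frac(A_{q_0})$ with the same group $G$. Let $S$ be the normalization of $A_{q_0}$ in it; we may assume $R\subseteq S$. Clearing denominators in the separability idempotent, we find $0\ne c\in A$ and $\sum s_i\otimes s_i'\in S\otimes_{A_{q_0}}S$, killed by all $s\otimes1-1\otimes s$, such that $\sum s_i\sigma(s_i')$ is $c$ for $\sigma=1$ and is $0$ otherwise. The map
$$\psi\colon B\to S\otimes_{A_{q_0}}\Ahat,\qquad\psi(b)=\sum s_i\otimes\Tr(s_i'b),$$
is $S$-linear, and its composite with the natural map to $B$ is multiplication by $c$. Choose also $0\ne a\in A$ with $a\omega\subseteq R$, and put $g=p^2ac$.

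Fix $q$ and put $N=dq^2$. By the Artin--Rees lemma there is $m\ge N$ such that every $R$-linear map $\omega^{\otimes q}\to S/\fq_mS$ agrees modulo $\fq_N$ with a map $\omega^{\otimes q}\to S$. Let $\phi\in\Hom_R(\omega,B/\fq_mB)$. Its $q$-fold product followed by $\psi$ is a map $\omega^{\otimes q}\to(S/\fq_mS)\otimes_{A_{q_0}}A_\infty$. By flatness this map lies in $\Hom_R(\omega^{\otimes q},S/\fq_mS)\otimes A_\infty$. Evaluate it at $1\otimes\dots\otimes1$. If $b\in A^+$ represents the image of $\phi(1)$ in $A^+/\fq_mA^+$, we conclude that
$$cb^q\in fA^++\fq_NA^+\quad\text{for some $f\in A^+$ with $f\omega^q\subseteq A^+$}.$$

Apply Lemma~\ref{skoda} to $c^{1/q}b$. A monomial with $N\alpha_i\ge1$ for some $i\ge1$ lies in $\fq A^+$. Any other has $\alpha_0\ge1/q-1/q^2$, and then $a^{1/q}f^{\alpha_0}\in A^+:\omega$. Indeed, for $x\in\omega$ we have, up to a root of unity,
$$a^{1/q}f^{1/q-1/q^2}x=(ax)^{1/q}(fx^q)^{1/q-1/q^2}\in A^+.$$
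Therefore $g^{1/q}b\in\fq A^++(A^+:\omega)$.

Let $K$ be a finitely generated ideal with $\fq B\subseteq K\subseteq K_m$. By what we have shown, there is a finitely generated $\fb\subseteq A^+:\omega$ such that $g^{1/q}K\subseteq\fq+\fb$ at some higher level. At that level the kernel and cokernel of multiplication by $g^{1/q}$ modulo $\fq$ have the same normalized length. Theorem~\ref{formula} now gives
$$\frac1n\lambda(K/\fq B)\le e_\fp(\fq A^+)-e_\fp(\fq A^++\fb)+e_\fp\big((\fq,g^{1/q})A^+\big).$$
Write $g=p^jg_1$ with $g_1\in A\setminus pA$. Since $p\in\fq$, the last term is at most
$$\frac jq\,\bar e_\fp(\fq A^+)+\bar e_\fp\big((\fq,g_1^{1/q})A^+\big),$$
which is $O(1/q)$ by Lemma~\ref{charp}~(3). Take the supremum over $K$, use \eqref{Km}, and let $q\to\infty$.
\end{proof}

\section{Excellent normal domains}

It remains to control the invariants on a dense open subset of $V(P)$. For this we use a single chart along that subset.

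\begin{Lma}\label{chart}
Let $R$ be as in Theorem~\ref{main}, and let $P\in V(p)$ have height $d$. After inverting an element outside $P$, the $P$-adic completion $R^*$ of $R$ is a normal domain that is a module-finite extension of a chart $A=C[[Z_2,\dots,Z_d]]$. Moreover, $\fp=(p,Z_2,\dots,Z_d)$ satisfies $\sqrt{\fp R^*}=PR^*$, and $A/\fp=R/P$ is regular.
\end{Lma}

\begin{proof}
After inverting an element, we may assume that $R/P$ is regular with a finite $p$-basis, and that $P$ is the radical of an ideal $(p,z_2,\dots,z_d)$. The map $R\to R^*$ is regular because $R$ is excellent. So $R^*$ is normal, and it is a domain because its spectrum is connected.

The cotangent complex of $R/P$ over $\mathbb F_p$ is a free module. By deformation theory there is a $p$-adically complete, $p$-torsion-free ring $C$ with $C/pC=R/P$, and $C\to R/P$ lifts to a map $C\to R^*$. Then $A=C[[Z_2,\dots,Z_d]]$ is a chart, with $p$-basis given by that of $R/P$ and the $Z_i$. Extend $C\to R^*$ by $Z_i\mapsto z_i$. Since $R^*/\fp R^*$ is finite over $A/\fp=R/P$, completeness shows that $R^*$ is finite over $A$. The local ring $R^*_\fp$ has dimension $d=\dim(A_\fp)$, so $A\to R^*$ is injective.
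\end{proof}

\begin{Prop}\label{generic}
Let $R$ be as in Theorem~\ref{main}, let $P\in V(p)$, and let $\eps>0$. For all $Q$ in a nonempty open subset of $V(P)$,
$$\ep(R_Q)\le\ep(R_P)+\eps\qquad\text{and}\qquad\sig(R_Q)\ge\sig(R_P)-\eps.$$
\end{Prop}

\begin{proof}
The rings $R$ and $R^*$ of Lemma~\ref{chart} have the same completions at the points of $V(P)$, so we may assume $R=R^*$. Every $Q\in V(P)$ is then the only prime of $R$ over $\fr=Q\cap A$, and $k(Q)=k(\fr)$. For each such $Q$, choose a sequence $\my$ in $A$ that gives a regular system of parameters of $(A/\fp)_\fr$.

Let $J\subseteq A^+$ be finitely generated and open at $\fp$, and let $\eta>0$. We claim that
\begin{equation}\label{spread}
e_\fr(J+(\my))\le e_\fp(J)+\eta
\end{equation}
for all $\fr$ in a nonempty open subset of $V(\fp)$. After shrinking this subset we may assume that $J$ contains a power of $\fp$. Choose $q$ and ideals $\fb_j\subseteq A^+$ as in \eqref{riemann}, each containing a power of $\fp$, whose Riemann sum is within $\eta/2$ of $e_\fp(J)$. Since $p^{j/q}(\fb_j+(\my))\subseteq J+(\my)$, we have
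$$e_\fr(J+(\my))\le\frac1q\sum_j\bar e_\fr(\fb_j+(\my)).$$
By \eqref{haar}, each nonzero term is an average of finitely many multiplicities over $\bar A$, and Lemma~\ref{spreadp} applies to each of these. This proves \eqref{spread}.

We have $QR_Q=(P+(\my))R_Q$. So the assertion on $\ep$ follows from \eqref{spread} with $J=PA^+$ and from Corollary~\ref{finite}.

For the signature, let $\omega=\Hom_A(R,A)$ and let $u$ generate the socle of $H^d_P(\omega_P)$. As $pu=0$, the class $u$ comes from $H^{d-1}_P(\omega_P/p\omega_P)$. After scaling by a unit, we can therefore write
$$u=\Big[\frac w{z_1\cdots z_d}\Big],\qquad w\in\omega,\quad z_1=p,\quad z_i=Z_i^k\ \ (i\ge2).$$
Put $\fq=(z_1,\dots,z_d)$. By the equality in Theorem~\ref{sup}, there is a finitely generated ideal $\fb\subseteq A^+:\omega$ with
$$[R:A]\big(e_\fp(\fq A^+)-e_\fp(\fq A^++\fb)\big)\ge\sig(R_P)-\eps/2.$$

The equation $Pu=0$ says that $P(z_1\cdots z_d)^{m-1}w\subseteq(z_1^m,\dots,z_d^m)\omega$ holds at $P$ for some $m$. This inclusion persists on a neighborhood of $P$. For $Q\in V(P)$ in that neighborhood, the \v Cech class of $w$ with respect to the parameters $z_1,\dots,z_d,\my$ is killed by $P$ and by $\my$, hence by $Q$. The ideal $A^+:\omega$ does not depend on the prime. So the inequality in Theorem~\ref{sup}, applied at $Q$ with the same $\fb$, gives
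$$\sig(R_Q)\ge[R:A]\Big(e_\fr\big((\fq,\my)A^+\big)-e_\fr\big((\fq,\my)A^++\fb\big)\Big).$$
By Theorem~\ref{formula} for the level $\Ahat$, we have $e_\fr((\fq,\my)A^+)=k^{d-1}=e_\fp(\fq A^+)$. Apply \eqref{spread} with $J=\fq A^++\fb$ and $\eta=\eps/(2[R:A])$ to conclude.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $r\in\mathbb R$, and let $U\subseteq\Spec(R/pR)$ be either $\{P:\sig(R_P)>r\}$ or $\{P:\ep(R_P)<r\}$. By Theorem~\ref{local}, $U$ is stable under generization. By Proposition~\ref{generic}, it contains a nonempty open subset of $V(P)$ for each $P\in U$. Hence $U$ is open by Proposition~\ref{nagata}.
\end{proof}

\begin{Cor}\label{positive}
Let $R$ be as in Theorem~\ref{main}. The set of $P\in V(p)$ with $\sig(R_P)>0$ is open in $V(p)$, and there is $\eps>0$ such that $\sig(R_P)\ge\eps$ on this set.
\end{Cor}

\begin{proof}
The open sets $\{\sig>1/m\}$ form an ascending chain in a Noetherian space.
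\end{proof}

\begin{Rem}
If $R$ is of finite type over $\ZZ$, or over $W(k)$ with $k$ perfect, then the closed points of $V(p)$ have perfect residue fields. By Theorem~\ref{agree}, at these points Theorem~\ref{main} and Corollary~\ref{positive} are statements about the invariants of \cite{CLMST}, computed with an arbitrary choice of parameters at each point.
\end{Rem}

\begin{Rem}
The hypothesis that $R/pR$ is F-finite was used to construct charts and in Lemma~\ref{charp}. In view of \cite{LM}, one expects Theorem~\ref{main} to hold without it, but we have not proved this.
\end{Rem}

\begin{thebibliography}{CLMST}

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. (2) \textbf{196} (2022), 1135--1275.

\bibitem[CF+]{CF} H.~Cai, A.~Fayolle, L.~Ma, K.~Schwede, I.~Smirnov, K.~Tucker and J.~Waldron, \emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

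\bibitem[CLMST]{CLMST} H.~Cai, S.~Lee, L.~Ma, K.~Schwede and K.~Tucker, \emph{Perfectoid signature, perfectoid Hilbert--Kunz multiplicity, and an application to local fundamental groups}, arXiv:2209.04046.

\bibitem[EY]{EY} F.~Enescu and Y.~Yao, \emph{The lower semicontinuity of the Frobenius splitting numbers}, Math. Proc. Cambridge Philos. Soc. \textbf{150} (2011), 35--46; arXiv:0912.0216.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Almost \'etale extensions}, Ast\'erisque \textbf{279} (2002), 185--270.

\bibitem[GR]{GR} O.~Gabber and L.~Ramero, \emph{Foundations for almost ring theory}, arXiv:math/0409584.

\bibitem[He]{He} R.~Heitmann, \emph{Extensions of plus closure}, J. Algebra \textbf{238} (2001), 801--826.

\bibitem[Ho]{Ho} M.~Hochster, \emph{Cyclic purity versus purity in excellent Noetherian rings}, Trans. Amer. Math. Soc. \textbf{231} (1977), 463--488.

\bibitem[HH]{HH} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990), 31--116.

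\bibitem[K]{K} E.~Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. \textbf{98} (1976), 999--1013.

\bibitem[KS]{KS} K.~Kurano and K.~Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. \textbf{61} (2021), 707--722.

\bibitem[LaM]{LaM} R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 783--835.

\bibitem[LM]{LM} S.~Lyu and C.~Meng, \emph{Uniform bounds in excellent $\mathbf F_p$-algebras and applications to semi-continuity}, arXiv:2503.13846.

\bibitem[Mo]{Mo} P.~Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. \textbf{263} (1983), 43--49.

\bibitem[P]{P} T.~Polstra, \emph{Uniform bounds in F-finite rings and lower semi-continuity of the F-signature}, Trans. Amer. Math. Soc. \textbf{370} (2018), 3147--3169.

\bibitem[PT]{PT} T.~Polstra and K.~Tucker, \emph{F-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory \textbf{12} (2018), 61--97.

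\bibitem[Sch]{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 245--313.

\bibitem[SB]{SB} N.~I.~Shepherd-Barron, \emph{On a problem of Ernst Kunz concerning certain characteristic functions of local rings}, Arch. Math. (Basel) \textbf{31} (1978), 562--564.

\bibitem[Sm]{Sm} I.~Smirnov, \emph{Upper semi-continuity of the Hilbert--Kunz multiplicity}, Compos. Math. \textbf{152} (2016), 477--488.

\bibitem[SH]{SH} I.~Swanson and C.~Huneke, \emph{Integral closure of ideals, rings, and modules}, London Math. Soc. Lecture Note Ser. \textbf{336}, Cambridge University Press, 2006.

\bibitem[T]{T} K.~Tucker, \emph{F-signature exists}, Invent. Math. \textbf{190} (2012), 743--765.

\bibitem[WY]{WY} K.-i.~Watanabe and K.-i.~Yoshida, \emph{Minimal relative Hilbert--Kunz multiplicity}, Illinois J. Math. \textbf{48} (2004), 273--294.

\bibitem[Y]{Y} Y.~Yao, \emph{Observations on the F-signature of local rings of characteristic $p$}, J. Algebra \textbf{299} (2006), 198--218.

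\end{thebibliography}

\end{document}
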